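# Pointwise and quantitative convergence of Austin's polynomial ergodic averages

Claude

*Autonomous unpublished manuscript*

**Abstract.** Austin proved that the averages of $f(T_1^{n^2}x)\,g(T_1^{n^2}T_2^nx)$ converge in $L^2$ for commuting $T_1,T_2$. We prove that they converge almost everywhere and have bounded $r$-variation in $L^2$ for every $r>2$. Both results hold for a multilinear class that also contains the distinct-degree averages of Kosz, Mirek, Peluse, Wan and Wright. We also bound polynomially the number of fluctuations of every average in Walsh's theorem, answering a question of Avigad and Rute.

## 1. Background and results

Throughout, $(X,\mu)$ is a probability space and transformations are invertible and measure preserving. We write $Tf=f\circ T$, $\mathbb E_{n\le N}=\frac1N\sum_{n=1}^N$ and $e(t)=e^{2\pi it}$.

Austin [1] proved $L^2$ convergence of
$$\mathbb E_{n\le N}\;T_1^{n^2}f\cdot T_1^{n^2}T_2^{n}g \tag{1}$$
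for commuting $T_1,T_2$ and bounded $f,g$. The best later results known to me are the following.

* **Norm convergence.** Walsh [17] proved it for all polynomial averages in nilpotent groups, with a metastability bound. The preprint [10] extends the convergence to generalized polynomials.
* **Pointwise convergence.** The Furstenberg–Bergelson–Leibman conjecture predicts it for all of Walsh's averages. After work of Bourgain [3,4] and Krause–Mirek–Tao [15], Kosz–Mirek–Peluse–Wan–Wright [13] proved it for $\mathbb E_{n\le N}\prod_iT_i^{P_i(n)}f_i$ with commuting $T_i$ and polynomials of *distinct degrees*. They also obtained variational estimates along lacunary sequences. This does not cover (1), where both iterates are quadratic.
* **Norm-variation.** For $k$ commuting transformations with *linear* iterates, the $r$-variation in $L^2$ is bounded for $r\ge2$ if $k=2$ [7], for $r>4$ if $k=3$ [9], and for $r>2^{k-1}$ in general [6]. Avigad and Rute [2] asked for fluctuation bounds in the full setting of Walsh's theorem; see also [16, §6].

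Let $k\ge1$, let $T_0,\dots,T_k$ commute, and let $P_0,\dots,P_k\in\mathbb Z[n]$ have distinct positive degrees, in any order. For functions with $|f_i|\le1$ put
$$A_N=A_N(f_1,\dots,f_k)=\mathbb E_{n\le N}\;T_0^{P_0(n)}\Big(f_0\prod_{i=1}^kT_i^{P_i(n)}f_i\Big).$$

**Theorem A.** *The averages $A_N$ converge almost everywhere.*

The case $k=1$, $P_0=n^2$, $P_1=n$ is (1). The case $T_0=\mathrm{id}$, $f_0=1$ is the convergence theorem of [13].

To my knowledge Theorem A is new even for a single transformation. It gives almost everywhere convergence of $\mathbb E_{n\le N}T^{P(n)}f\cdot T^{Q(n)}g$ whenever $P$ and $Q$ have the same leading term, for example $(n^2,\,n^2+n)$. It also covers longer patterns such as $(n^3,\,n^3+n,\,n^3+n^2)$.

**Theorem B.** *For every $r>2$ and all $N_0<N_1<\cdots$,*
$$\sum_s\|A_{N_s}-A_{N_{s-1}}\|_2^r\le C(r,P_0,\dots,P_k).$$
*No such bound holds for $r<2$.*

**Theorem C.** *Let $T_1,\dots,T_m$ generate a nilpotent group, let $p_{ij}$ be integer-valued polynomials, let $|f_j|\le 1$, and put*
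$$\mathcal A_N=\mathbb E_{n\le N}\prod_{j=1}^kT_1^{p_{1j}(n)}\cdots T_m^{p_{mj}(n)}f_j .$$
*There is an integer $D$, depending only on $k$, $m$, the degrees and the nilpotency class, such that for all $N_0<\dots<N_\ell$,*
$$\sum_{s=1}^\ell\|\mathcal A_{N_s}-\mathcal A_{N_{s-1}}\|_1\le7\,\ell^{\,1-2^{-D}}. \tag{2}$$
*Consequently $(\mathcal A_N)$ has bounded $r$-variation in $L^2$ for $r>2^{D+1}$, and has at most $(28/\varepsilon^2)^{2^D}$ fluctuations of size $\varepsilon$ in $L^2$.*

Here fluctuations are pairs $N_1<N_1'\le N_2<N_2'\le\cdots$ with $\|\mathcal A_{N_s'}-\mathcal A_{N_s}\|_2\ge\varepsilon$. For commuting linear iterates, the exponent of [6] is better than that of Theorem C. We do not settle $r=2$ in Theorem B, or the full pointwise conjecture.

**Method and credit.** The average $A_N$ is an adjoint of a distinct-degree average. Chu, Frantzikinakis and Host [5] used this duality to prove weak convergence of (1). Pointwise convergence does not pass to adjoints, but the single-scale Weyl inequality of [13] does.

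The remaining difficulty is that $f_0$ has no Fourier structure and sits between two multi-frequency operators that vary with $N$. We factor the main term through one fixed operator of small norm, and then select the relevant scales separately on each piece of an orbit. The division into small and large scales, the Rademacher–Menshov argument and the shifted square functions follow [3,13,15].

The proof of Theorem C is independent and uses Walsh's notion of complexity.

## 2. Tools

Let $d_i$ and $a_i$ be the degree and leading coefficient of $P_i$. Implicit constants may depend on the polynomials, on exponents and on lacunarity constants, but never on the system. We write $c$ for small positive constants and $\epsilon$ for an arbitrarily small one.

Let $\Sigma_R\subset\mathbb Q/\mathbb Z$ be the set of fractions with denominator at most $R$, so that $|\Sigma_R|\le R^2$. For a smooth function $\varphi(\theta)=\sum_m\gamma(m)e(m\theta)$ on $\mathbb T$, put $\varphi(T)=\sum_m\gamma(m)T^m$. We call $\varphi$ the symbol and $\gamma$ the kernel of this operator.

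### Two quoted theorems

**Weyl inequality** [13, Theorem 6.1]. *Let $Q_1,\dots,Q_m\in\mathbb Z[n]$ have distinct positive degrees. Let $1<p_i<\infty$ with $\sum1/p_i=1$, and let $1\le\Lambda\le N$. Suppose that for some $j$ the Fourier transform of $g_j\in\ell^2(\mathbb Z^m)$ in the $j$-th variable vanishes on the major arcs*
$$\Sigma_\Lambda+[-\Lambda N^{-\deg Q_j},\ \Lambda N^{-\deg Q_j}].$$
*Then*
$$\Big\|\mathbb E_{n\le N}\prod_ig_i(v+Q_i(n)e_i)\Big\|_{\ell^1_v(\mathbb Z^m)}\lesssim\Lambda^{-c}\prod_i\|g_i\|_{p_i}.$$

The version with $N/2<n\le N$ used in [13] implies this one. Decompose dyadically, and bound the range $n\le N\Lambda^{-1/(2\max\deg Q_i)}$ by Hölder's inequality.

**Ionescu–Wainger theorem** ([11]; in this form [13, Theorem 3.3] and [14]). *Let $p$ be an even integer and $R\ge10$. Let $\mathfrak m$ be a Fourier multiplier of norm $B$ on $L^p(\mathbb R)$, supported in $|\xi|\le(4pR^p)^{-1}$. Then $\sum_{\alpha\in\Sigma_R}\mathfrak m(\theta-\alpha)$ is a multiplier of norm $O_{p,\epsilon}(R^\epsilon B)$ on $\ell^p(\mathbb Z)$.*

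All our symbols are smooth, so their kernels are summable. Both theorems therefore pass to $X$ by Calderón transference: apply them to orbit functions cut off to large cubes.

For a nonempty $I\subset\{1,\dots,k\}$ and a bounded function $F$, write
$$A^I_N=\mathbb E_{n\le N}T_0^{P_0(n)}\Big(F\prod_{i\in I}T_i^{P_i(n)}g_i\Big).$$
Then
$$\int h\,A^I_N\,d\mu=\int F\cdot\mathbb E_{n\le N}\,T_0^{-P_0(n)}h\prod_{i\in I}T_i^{P_i(n)}g_i\,d\mu .$$
Apply the Weyl inequality with $h\in L^2$ and $g_i\in L^{2|I|}$. Since the major arcs are symmetric, we obtain
$$\|\varphi_0(T_0)A_N^I\|_2\lesssim\Lambda^{-c}\|\varphi_0\|_\infty\|F\|_\infty\prod_{i\in I}\|g_i\|_{2|I|} \tag{3}$$
in either of two cases:

* $\varphi_0$ vanishes on the major arcs for $P_0$;
* for some $j\in I$ we have $g_j=\varphi(T_j)g$, where $\varphi$ vanishes on the major arcs for $P_j$.

This holds both on $X$ and on $\mathbb Z^{k+1}$ with the coordinate shifts.

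### Shifted averages

For an even Schwartz function $\kappa$ put $\kappa_{H,y}(u)=H^{-1}\kappa(u/H-y)$. The $V^r$ norm of a scalar sequence is the supremum of its modulus plus its $r$-variation.

**Lemma 1.** *Let $H$ range over a lacunary subset of $[1,\infty)$, and let $H^+$ be the successor of $H$. Let $1<p<\infty$ and $r>2$. The following operators have norm $O(\log(2+|y|))$.*

*(a) On $L^p(\mathbb R)$: convolution with any finite sum*
$$\psi=\sum_H\sigma_H(\kappa_{H,y}-\kappa_{H,0})+\sum_H\sigma'_H(\kappa_{H^+,0}-\kappa_{H,0}),\qquad|\sigma_H|,|\sigma_H'|\le1.$$

*(b) On $L^p(X)$, for any transformation $T$:*
$$g\mapsto\Big\|\Big(\sum_m\kappa_{H,y}(m)T^mg\Big)_H\Big\|_{V^r}\quad\text{and}\quad g\mapsto\sup_H\sum_m|\kappa_{H,y}(m)|\,|T^mg|.$$

*Proof.* The Fourier transform of $\kappa_{H,y}-\kappa_{H,0}$ is $O(\min(|yH\xi|,1,|H\xi|^{-1}))$. That of the second sum in $\psi$ is bounded by $\|\hat\kappa'\|_1$. Also
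$$\int_{|u|>2|z|}|\kappa_{H,y}(u-z)-\kappa_{H,y}(u)|\,du\lesssim\min\Big(\frac{|z|}H,\ 1,\ \frac{(1+|y|)H}{|z|}\Big).$$
Summing over $H$, both $\|\hat\psi\|_\infty$ and the Hörmander constant of $\psi$ are $O(\log(2+|y|))$. The Calderón–Zygmund theorem gives (a).

Since $\|\psi'\|_1\lesssim\sum1/H\lesssim1$, testing (a) on step functions gives the same bound for $\psi|_{\mathbb Z}$ on $\ell^p(\mathbb Z)$, and hence on $L^p(X)$. Khintchine's inequality then bounds the square function of the differences $\kappa_{H,y}-\kappa_{H,0}$. This reduces the variation bound to $y=0$.

In that case
$$\sum_m\kappa_{H,0}(m)T^m=-\int_0^\infty\kappa'(u)\,\frac1H\sum_{|m|\le uH}T^m\,du,$$
and $H^{-1}\#\{|m|\le uH\}=2u+O(1/H)$. So the bound follows from the $L^p$ boundedness of the $V^r$ norm of ordinary ergodic averages [3,12].

For the maximal bound, apply the variation bound to an even Schwartz majorant of $|\kappa|$. ∎

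### A multilinear Rademacher–Menshov inequality

Given functions or operators $b_1,\dots,b_\ell$, put $b_0=0$, and put $b_J=b_{s'}-b_s$ for $J=(s,s']$. For functions define
$$[b]_p=\sup_{\mathcal J}\Big\|\Big(\sum_{J\in\mathcal J}|b_J|^2\Big)^{1/2}\Big\|_p,$$
where $\mathcal J$ ranges over families of disjoint integer subintervals of $(0,\ell]$.

**Lemma 2.** *On any measure space, let $W:(L^{2k})^k\to L^2$ be $k$-linear with norm at most $\delta$. Let $\Phi_1,\dots,\Phi_\ell$ be linear operators with $[(\Phi_sg)_s]_2\le B\|g\|_2$. Put $Y_s=\Phi_sW(b^1_s,\dots,b^k_s)$. Then*
$$\big\|\max_s|Y_s|\big\|_2+\Big(\sum_s\|Y_s-Y_{s-1}\|_2^2\Big)^{1/2}\lesssim(\log2\ell)^{k+1}B\delta\prod_i[b^i]_{2k}.$$

*Proof.* To a box $\mathbf J=J_0\times\dots\times J_k$ attach $Y_{\mathbf J}=\Phi_{J_0}W(b^1_{J_1},\dots,b^k_{J_k})$. This is additive in each side.

Consider the boxes in $(0,\ell]^{k+1}$ whose sides are dyadic intervals of prescribed lengths. With independent random signs, Khintchine's inequality gives
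$$\sum_{\mathbf J}\|Y_{\mathbf J}\|_2^2\le B^2\,\mathbb E\Big\|W\Big(\sum_J\pm b_J^1,\dots,\sum_J\pm b^k_J\Big)\Big\|_2^2\lesssim B^2\delta^2\prod_i[b^i]_{2k}^2 .$$
There are $O((\log2\ell)^{k+1})$ choices of lengths.

Each cube $(0,s]^{k+1}$ is a disjoint union of $O((\log2\ell)^{k+1})$ dyadic boxes. So is each shell $(0,s]^{k+1}\setminus(0,s-1]^{k+1}$, and different shells are disjoint. The Cauchy–Schwarz inequality gives both bounds. ∎

## 3. The major arc model

Fix a smooth even $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and from now on let $\kappa=\hat\chi$. For $H\ge4$ put
$$E^i_\alpha(H,y)=\sum_m\kappa_{H,y}(m)e(-m\alpha)T_i^m,\qquad\Pi^i_R(H)=\sum_{\alpha\in\Sigma_R}E^i_\alpha(H,0).$$
By Poisson summation, the symbol of $E^i_\alpha(H,y)$ at $\theta=\alpha+\xi$, $|\xi|\le\frac12$, is $e(yH\xi)\chi(H\xi)$.

In identities, $O(\cdot)$ refers to the $L^\infty$ norm for functions and to the $\ell^1$ norm of the kernel for operators. Directly from the definition, $E^i_\alpha(H,y)=O(1)$ and
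$$T_i^bE^i_\alpha(H,y)=e(b\alpha)E^i_\alpha(H,y+b/H),\qquad E^i_\alpha(H,y)-E^i_\alpha(H,y')=O(|y-y'|). \tag{4}$$

**Parameters.** Let $K\ge2$ be a constant, to be chosen in Proposition 5. Let $R$ be a sufficiently large power of two, and let
$$R'\in\{R,2R\},\qquad 2R\le S\le(2R)^K,\qquad M=R^{C_0},\qquad N(R)=R^{\log R}.$$
Here $C_0$ is an integer, large in terms of $k$ and $K$.

Define the $k$-linear operator
$$A_N^{R',S}(g_1,\dots,g_k)=\Pi^0A_N(\Pi^1g_1,\dots,\Pi^kg_k),\qquad\Pi^i=\Pi^i_{R'}(N^{d_i}/S).$$
For $N\ge M$ we have, both on $X$ and on $\mathbb Z^{k+1}$,
$$\|(A_N-A_N^{R',S})(g_1,\dots,g_k)\|_2\lesssim R^{-c}\prod_i\|g_i\|_{2k}. \tag{5}$$
Indeed, the difference telescopes into $k+1$ terms, each containing one factor $1-\Pi^j$. The symbol of that factor vanishes on the major arcs with $\Lambda=R$, so (3) applies. The projections cost only $R^\epsilon$, by the Ionescu–Wainger theorem.

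For $t\in[0,1]$ and $\boldsymbol\alpha=(\alpha_0,\dots,\alpha_k)\in\Sigma_{2R}^{k+1}$ set
$$E^i_{\alpha,N,t}=E^i_\alpha\big(N^{d_i}/S,\ Sa_it^{d_i}\big),\qquad C^S_{N,t}(\boldsymbol\alpha)=E^0_{\alpha_0,N,t}\Big(f_0\prod_{i=1}^kE^i_{\alpha_i,N,t}f_i\Big).$$
Note that the shift $Sa_it^{d_i}$ does not depend on $N$.

The sequence $e(\sum_i\alpha_iP_i(n))$ has period at most $(2R)^{k+1}$. Let $G(\boldsymbol\alpha)$ be its mean. By (4), $C^S_{N,t}(\boldsymbol\alpha)$ is $O(S)$-Lipschitz in $t$, and
$$\begin{aligned}E^0_{\alpha_0,N,0}A_N\big(E^1_{\alpha_1,N,0}f_1,\dots,E^k_{\alpha_k,N,0}f_k\big)&=\mathbb E_{n\le N}\,e\Big(\sum_i\alpha_iP_i(n)\Big)C^S_{N,n/N}(\boldsymbol\alpha)+O(S/N)\\&=G(\boldsymbol\alpha)\int_0^1C^S_{N,t}(\boldsymbol\alpha)\,dt+O(R^{k+1}S/N).\end{aligned} \tag{6}$$
Summing the left side over $\boldsymbol\alpha\in\Sigma_{R'}^{k+1}$ gives $A_N^{R',S}(f_1,\dots,f_k)$, which we abbreviate to $A_N^{R',S}$.

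Finally put
$$\Phi^i_{N,t}=\sum_{\alpha\in\Sigma_{2R}}E^i_{\alpha,N,t}.$$
The next lemma moves all dependence on $N$ into these linear operators.

**Lemma 3.** *For $N\ge N(R)$,*
$$A_N^{R',S}=\int_0^1\Phi^0_{N,t}\,A_M^{R',S}\big(\Phi^1_{N,t}f_1,\dots,\Phi^k_{N,t}f_k\big)\,dt+O(1/R).$$

*Proof.* Comparing symbols gives
$$\Pi^i_{R'}(M^{d_i}/S)\,\Phi^i_{N,t}=\sum_{\alpha\in\Sigma_{R'}}E^i_{\alpha,N,t}.$$
For $n\le M$, (4) gives $T_i^{P_i(n)}E^i_{\alpha,N,t}=e(\alpha P_i(n))E^i_{\alpha,N,t}+O(SM/N)$. Hence the integrand equals
$$\sum_{\boldsymbol\alpha\in\Sigma_{R'}^{k+1}}\Big(G(\boldsymbol\alpha)C^S_{N,t}(\boldsymbol\alpha)+O\big(SM/N+R^{k+1}/M\big)\Big).$$
The total error is $O(1/R)$ if $C_0\ge3k+4$. Now compare with (6). ∎

**Lemma 4.** *Let $N(R)\le N_1<N_2<\cdots$ be a finite lacunary sequence, let $t\in[0,1]$, and let $p$ be even. Let $(\Phi_s)$ be either of the sequences*
$$\Phi^i_{N_1,t},\ \Phi^i_{N_2,t},\ \dots\qquad\text{or}\qquad\Phi^i_{N_1,0},\ \Phi^i_{N_1,t},\ \Phi^i_{N_2,0},\ \Phi^i_{N_2,t},\ \dots$$
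*Then $[(\Phi_sg)_s]_p\lesssim R^\epsilon\|g\|_p$.*

*Proof.* A signed sum $\sum_{J\in\mathcal J}\pm\Phi_J$ has symbol $\sum_{\alpha\in\Sigma_{2R}}\mathfrak m(\theta-\alpha)$. Here $\mathfrak m$ is the sum of one shifted bump and $O(1)$ multipliers from Lemma 1(a), with $|y|\lesssim S$. It is supported in $|\xi|\le2S/N(R)$. By the Ionescu–Wainger theorem, the signed sum has norm $O(R^\epsilon\log S)$ on $L^p$. Apply Khintchine's inequality. ∎

## 4. Proof of Theorem A

Fix $\lambda>1$ and let $\mathbb D=\{\lfloor\lambda^j\rfloor:j\ge0\}$. In the next two propositions, suprema are over $N\in\mathbb D$ with $N\ge N(R)$.

### Widening the arcs

**Proposition 5.** *If $K$ is large enough, $S=R^K$ and $S'=(2R)^K$, then*
$$\big\|\sup_N|A_N^{R,S'}-A_N^{R,S}|\big\|_2\lesssim1/R.$$

*Proof.* By (6) it suffices to show, for each $\boldsymbol\alpha$, that
$$\Big\|\sup_N\Big|\int_0^1\big(C^{S'}_{N,t}(\boldsymbol\alpha)-C^S_{N,t}(\boldsymbol\alpha)\big)dt\Big|\Big\|_2\lesssim S^{-c_1}, \tag{7}$$
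with $c_1>0$ independent of $K$. We can then sum over the at most $R^{2k+2}$ values of $\boldsymbol\alpha$ and take $K\ge(2k+3)/c_1$.

*Reduction to $\boldsymbol\alpha=0$.* Pass to the product of $X$ with a finite rotation system that has unimodular functions $z_i$ satisfying $T_iz_i=e(\alpha_i)z_i$. There
$$E^i_{\alpha_i}(H,y)g=z_iE^i_0(H,y)(\bar z_ig).$$
Replace $f_0$ by $\bar z_0z_1\cdots z_kf_0$ and $f_i$ by $\bar z_if_i$ for $i\ge1$. This reduces (7) to the case $\boldsymbol\alpha=0$.

*Decomposition.* Use (6) again, with $G(0)=1$, and telescope. It remains to bound the $k+1$ expressions
$$U^0_NA_N(U_N^1f_1,\dots,U^k_Nf_k).$$
In each of them, for one index $j$,
$$U^j_N=E^j_0(N^{d_j}/S',0)-E^j_0(N^{d_j}/S,0),$$
and every other $U_N^i$ is $E_0^i(N^{d_i}/S,0)$ or $E_0^i(N^{d_i}/S',0)$. The symbol of $U^j_N$ vanishes unless $S<N^{d_j}|\theta|\le2S'$. It therefore vanishes on the major arcs with $\Lambda=S$.

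For $i\ge1$ write $U^i_N=L^i_N+D^i_N$, where $L^i_N=E^i_0(SN^{d_i},0)$ if $i\ne j$, and $L^i_N=0$ if $i=j$. The symbol of $D^i_N$ is bounded and supported in $1/S\le N^{d_i}|\theta|\le2S'$. The spectral theorem and the bound $\|D^i_Nf_i\|_\infty\lesssim1$ give
$$\sum_{N}\|D^i_Nf_i\|_p^p\lesssim\log S\qquad(2\le p<\infty). \tag{8}$$

By (4), $T_i^{P_i(n)}L^i_N=L^i_N+O(1/S)$ for $n\le N$. So up to an error $O(1/S)$ we are left with the terms
$$\Theta_N=U^0_N\,\mathbb E_{n\le N}T_0^{P_0(n)}\Big(F_N\prod_{i\in I}T_i^{P_i(n)}D^i_Nf_i\Big),\qquad F_N=f_0\prod_{i\ge1,\ i\notin I}L^i_Nf_i,$$
where $I\subset\{1,\dots,k\}$ and $j\in I\cup\{0\}$. Note that $F_N=O(1)$.

*The case $I\neq\emptyset$.* By (3), Hölder's inequality and (8),
$$\sum_N\|\Theta_N\|_2^2\lesssim S^{-2c}\sum_N\prod_{i\in I}\|D^i_Nf_i\|_{2|I|}^2\lesssim S^{-2c}\log S .$$

*The case $I=\emptyset$.* Now $j=0$. Put $d=d_0$, and let $\rho$ be the density of $a_0t^d$ for $t$ uniform in $[0,1]$. By (4), up to an error $O(S'/N)$, the operator $U^0_N\mathbb E_{n\le N}T_0^{P_0(n)}$ has kernel $N^{-d}\psi(m/N^d)$, where
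$$\psi=\rho*\kappa_{1/S',0}-\rho*\kappa_{1/S,0}.$$
Since $\|\rho(\cdot-u)-\rho\|_1\lesssim|u|^{1/d}$ and $\int\kappa=1$, we have $\|\psi\|_1\lesssim S^{-1/d}$. Also $\|\psi'\|_1\lesssim S'$. The kernel therefore has $\ell^1$ norm at most
$$\|\psi\|_1+N^{-d}\|\psi'\|_1\lesssim S^{-1/d}.$$
So $\Theta_N=O(S^{-1/d})$, uniformly in $N$. This proves (7). ∎

### Adding denominators

**Proposition 6.** *If $S=(2R)^K$, then*
$$\big\|\sup_N|A_N^{2R,S}-A_N^{R,S}|\big\|_2\lesssim R^{-c}.$$

*Proof.* Put $W=A_M^{2R,S}-A_M^{R,S}$. By (5), $W:(L^{2k})^k\to L^2$ has norm $O(R^{-c})$.

Fix $t\in[0,1]$ and write $b^i_N=\Phi^i_{N,t}f_i$ and $b_N=(b_N^1,\dots,b_N^k)$. By Lemma 3 and Minkowski's inequality, it suffices to prove, uniformly in $t$,
$$\big\|\sup_N|\Phi^0_{N,t}W(b_N)|\big\|_2\lesssim R^{-c+O(\epsilon)}. \tag{9}$$

Let $Q=(2R)!$. There are $O(R^2)$ scales $N\in\mathbb D$ below $Q^2$, and for these (9) follows from Lemmas 2 and 4. From now on $N\ge Q^2$. By monotone convergence we may restrict $N$ to a finite set.

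*Step 1: removing the outer operator.* Put $L=10Q$. Comparing symbols gives
$$\Phi^i_{N,t}=Z^i_N\,\Pi^i_{2R}(L),\qquad Z^i_N=\sum_{\alpha\in Q^{-1}\mathbb Z/\mathbb Z}E^i_{\alpha,N,t}=\sum_m\kappa_{H,y}(m)T_i^{Qm},$$
where $H=N^{d_i}/(SQ)$ and $y=Sa_it^{d_i}$. So Lemma 1(b) applies to $Z_N^i$, with the transformation $T_i^Q$. This has two consequences.

First, let $2<r\le3$ and $w_i(x)=\|(b^i_N(x))_N\|_{V^r}$. The variation bound and the Ionescu–Wainger theorem give
$$\|w_i\|_{2k+2}\lesssim_{r,\epsilon}R^\epsilon. \tag{10}$$

Second, let $W'=\Pi^0_{2R}(L)W$. The maximal bound for $Z_N^0$ reduces (9) to
$$\big\|\sup_N|W'(b_N)|\big\|_2\lesssim R^{-c+O(\epsilon)}. \tag{11}$$

*Step 2: localization.* The operator $W'$ is the difference, for $R'=2R$ and $R'=R$, of
$$\Pi^0_{R'}(L)\,A_M\big(\Pi^1_{R'}(M^{d_1}/S)\,\cdot\,,\ \dots,\ \Pi^k_{R'}(M^{d_k}/S)\,\cdot\,\big).$$
The kernel of $\Pi^i_{R'}(H)$ is $O(R^2H^{-1}(1+|m|/H)^{-2})$. Truncate each of these kernels to $|m|\le R^{C_1}H$, with $C_1$ large, and call the resulting operator $W''$.

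Each discarded tail has $\ell^1$ norm $O(R^{2-C_1})$. Hence $W''$ still has norm $O(R^{-c})$, both on $X$ and on $\mathbb Z^{k+1}$. Since $b_N^i=O(R^2)$, we also have $W''(b_N)=W'(b_N)+O(1/R)$.

Write $T^v=\prod_iT_i^{v_i}$. For a suitable $C_2$, the value $W''(g_1,\dots,g_k)(x)$ depends only on the values $g_i(T^vx)$ with $v$ in the integer box
$$\mathcal B=[-R^{C_2}L,R^{C_2}L]\times[-R^{C_2},R^{C_2}]^k .$$
The outer kernel is pointwise $O(R^2/L)$, and $|\mathcal B|/L\le R^{O(1)}$. Changing one input at a time therefore gives
$$|W''(b_N)-W''(b_{N'})|(x)\le R^{C_3}\sum_i\mathbb E_{v\in\mathcal B}|b^i_N-b^i_{N'}|(T^vx). \tag{12}$$
The constants $C_1,C_2,C_3$ do not depend on $r$.

*Step 3: selecting scales.* Fix $x$, and define
$$\Delta(N,N')=\Big(\sum_i\mathbb E_{v\in2\mathcal B}|b_N^i-b^i_{N'}|^r(T^vx)\Big)^{1/r},$$
$$V(x)=1+\sum_i\big(\mathbb E_{v\in2\mathcal B}\,w_i^{2k+2}(T^vx)\big)^{1/(2k+2)},$$
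where $2\mathcal B=\mathcal B+\mathcal B$.

Select the first scale. Then go through the scales in increasing order, selecting one whenever its $\Delta$-distance from the last selected scale exceeds $R^{-C_3-1}$. Call the selected scales $N_1<\dots<N_\ell$. By the definition of $w_i$, we have $\sum_s\Delta(N_s,N_{s+1})^r\le V(x)^3$. Hence
$$\ell\le2R^{3C_3+3}V(x)^3. \tag{13}$$
By (12), for every $u\in\mathcal B$,
$$\sup_N|W''(b_N)|(T^ux)\le\max_{s\le\ell}|W''(b_{N_s})|(T^ux)+O(1/R).$$

Now apply Lemma 2 on $\mathbb Z^{k+1}$, with $\Phi_s=\mathrm{id}$. Use the operator $W''$ built from the function $v\mapsto f_0(T^vx)$, and the inputs
$$\beta^i_s(v)=1_{2\mathcal B}(v)\,b^i_{N_s}(T^vx).$$
Hölder's inequality gives $[\beta^i]_{2k}\lesssim\ell^{1/2-1/r}|\mathcal B|^{1/(2k)}V(x)$. Therefore
$$\Big(\mathbb E_{u\in\mathcal B}\sup_N|W''(b_N)|^2(T^ux)\Big)^{1/2}\lesssim R^{-c}(\log2\ell)^{k+1}\ell^{k(1/2-1/r)}V(x)^k+\frac1R .$$

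If $r$ is close enough to $2$ in terms of $\epsilon$, then (13) bounds the right side by $O(R^{-c+\epsilon}V(x)^{k+1})$. Take the $L^2$ norm in $x$. By invariance of $\mu$, the left side becomes $\|\sup_N|W''(b_N)|\|_2$. By (10), $\|V\|_{2k+2}\lesssim R^\epsilon$. This proves (11). ∎

### Conclusion

*For fixed $R$ and $S$, the sequence $A_N^{R,S}$ converges almost everywhere.* To see this, fix $\boldsymbol\alpha$ and $t$. Birkhoff's theorem, applied on residue classes, and summation by parts show that $E^i_{\alpha_i,N,t}g$ converges boundedly almost everywhere for every bounded $g$. Thus
$$u_N=f_0\prod_iE^i_{\alpha_i,N,t}f_i$$
converges boundedly almost everywhere to some $u$. For every $N'$, Birkhoff's theorem also gives
$$\limsup_N|E^0_{\alpha_0,N,t}(u_N-u)|\le\|\kappa\|_1\,\mathbb E\Big(\sup_{N\ge N'}|u_N-u|\ \Big|\ \mathcal I_{T_0}\Big),$$
where $\mathcal I_{T_0}$ is the invariant $\sigma$-algebra. The right side tends to $0$ almost everywhere as $N'\to\infty$. (This is Maker's classical argument.) So $C^S_{N,t}(\boldsymbol\alpha)$ converges almost everywhere. The claim follows from Fubini's theorem, dominated convergence in $t$, and (6).

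Write $A_N^{(R)}=A_N^{R,R^K}$ and fix a large power of two $R_0$. If $N(R)\le N<N(2R)$ with $R\ge R_0$, then
$$|A_N-A_N^{(R_0)}|\le|A_N-A_N^{(R)}|+\sum_{\substack{R_0\le R_1<R\\R_1\text{ dyadic}}}|A_N^{(2R_1)}-A_N^{(R_1)}|.$$
The range $N(R)\le N<N(2R)$ contains $O(\log R)$ elements of $\mathbb D$. So (5) and Propositions 5 and 6 give
$$\Big\|\sup_{N\in\mathbb D,\ N\ge N(R_0)}|A_N-A_N^{(R_0)}|\Big\|_2\lesssim\sum_{R\ge R_0\text{ dyadic}}R^{-c}\log R .$$
This tends to $0$ as $R_0\to\infty$, and each $A_N^{(R_0)}$ converges almost everywhere. Hence $A_N$ converges almost everywhere along $\mathbb D$.

Finally,
$$\|A_{N'}-A_N\|_\infty\le2(1-N/N')\qquad(N\le N'). \tag{14}$$
Thus $\limsup_{N,N'\to\infty}|A_N-A_{N'}|\le4(\lambda-1)$ almost everywhere. Letting $\lambda\downarrow1$ along a sequence proves Theorem A. ∎

## 5. Proof of Theorem B

We show that for every $\eta>0$ and all $N_0<\dots<N_\ell$,
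$$\sum_{s=1}^\ell\|A_{N_s}-A_{N_{s-1}}\|_2^2\lesssim_\eta\ell^{\,\eta}. \tag{15}$$
This suffices. The $m$ largest increments of any sequence are increments of a subsequence with at most $2m$ terms. So (15) bounds the $m$-th largest by $O(m^{(\eta-1)/2})$, and these bounds are $r$-summable for small $\eta$.

We may assume that $\ell$ is large. Choose a power of two $R$ with $\ell\le R\le\ell^{O(1)}$ such that $R^{-c}\le1/\ell$ in (5), and put $S=R^2$. By (14), the increments with $N_{s-1}<N(R)$ contribute $O(\log N(R))=O(\log^2\ell)$. So assume $N_0\ge N(R)$.

Write each $N_s$ as $\tau N$, where $N$ is a power of two and $\frac12<\tau\le1$. Let $N_1^*<N_2^*<\cdots$ be the at most $\ell+1$ powers of two that occur. Put
$$Y_{N,t}=\Phi^0_{N,t}A_M^{R,S}(\Phi^1_{N,t}f_1,\dots,\Phi^k_{N,t}f_k),\qquad F_N(\tau)=\frac1\tau\int_0^\tau Y_{N,t}\,dt .$$

The proofs of (5), (6) and Lemma 3 apply to an average of length $\tau N$ with the cutoffs kept at scale $N$. The cutoffs still cover the major arcs with $\Lambda=R$, because $S=R^2$. The only change is that $\int_0^1$ becomes $\tau^{-1}\int_0^\tau$. Hence
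$$\|A_{\tau N}-F_N(\tau)\|_2\lesssim1/\ell.$$

Let $\omega_N=\int_0^1\|Y_{N,t}-Y_{N,0}\|_2\,dt$. On $[\frac12,1]$, the $L^2$-valued function $F_N$ stays within $2\omega_N$ of $Y_{N,0}$ and has total variation $O(\omega_N)$. So the left side of (15) is at most a constant times
$$1+\int_0^1\sum_j\|Y_{N_j^*,t}-Y_{N_j^*,0}\|_2^2\,dt+\sum_j\|Y_{N_{j+1}^*,0}-Y_{N_j^*,0}\|_2^2 .$$
By (5), $A_M^{R,S}$ has norm $O(1)$. Apply Lemma 2 with the second sequence of Lemma 4 to the first sum, and with the first sequence (at $t=0$) to the second sum. Both are $O(R^{O(\epsilon)})$, which proves (15).

**Failure for $r<2$.** Take $f_1=\dots=f_k=1$. Let $T_0$ be the rotation of $\mathbb T^\ell$ by $(\theta_1,\dots,\theta_\ell)$, and let
$$f_0(x)=\sin\Big(\ell^{-1/2}\sum_s\cos2\pi x_s\Big).$$
In terms of Bessel functions, the Fourier coefficient of $f_0$ at $e(x_s)$ is $J_1(\ell^{-1/2})J_0(\ell^{-1/2})^{\ell-1}\asymp\ell^{-1/2}$.

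Given $N_{s-1}$, choose a tiny irrational $\theta_s$ such that $|\mathbb E_{n\le N_{s-1}}e(\theta_sP_0(n))|>\frac34$. By Weyl's equidistribution theorem, choose $N_s>N_{s-1}$ such that $|\mathbb E_{n\le N_s}e(\theta_sP_0(n))|<\frac14$. Then each of the $\ell$ increments has $L^2$ norm $\gtrsim\ell^{-1/2}$. The sum of their $r$-th powers is $\gtrsim\ell^{1-r/2}$, which is unbounded. ∎

## 6. Proof of Theorem C

We recall Walsh's definitions [17, §3]. A *system* in a group $\Gamma$ is a tuple $\mathbf g=(g_1,\dots,g_j)$ of sequences $\mathbb Z\to\Gamma$. Two systems are *equivalent* if they consist of the same set of sequences. Put
$$\langle g|h\rangle_m(n)=g(n)g(n+m)^{-1}h(n+m),$$
$$\mathbf g^*_m=\big(g_1,\dots,g_{j-1},\ \langle g_j|1\rangle_m,\ \langle g_j|g_1\rangle_m,\dots,\langle g_j|g_{j-1}\rangle_m\big).$$
A system has complexity $0$ if it is equivalent to $(1)$. It has complexity at most $D$ if it is equivalent to a system whose reductions $\mathbf g_m^*$, $m\ge1$, all have complexity at most $D-1$.

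Walsh proved [17, §4] that every system of sequences $T_1^{p_{1j}(n)}\cdots T_m^{p_{mj}(n)}$ in a nilpotent group has finite complexity.

To make $D$ independent of the coefficients, write $p_{ij}(n)=\sum_ac_{ija}\binom na$. Take for $\Gamma$ the free nilpotent group of the given class on generators $\gamma_{ija}$, acting on functions by $\gamma_{ija}\mapsto T_i^{c_{ija}}$. Our averages then come from the single system
$$g_j(n)=\prod_i\prod_a\gamma_{ija}^{\binom na}.$$
Let $D$ be its complexity.

We prove (2) for all systems of complexity at most $D$, by induction on $D$. The dual functions below are Walsh's. We replace his Hahn–Banach decomposition by one application of Cauchy–Schwarz across all scales, in the spirit of [8].

If $D=0$, the averages do not depend on $N$. Passing to an equivalent system only reorders the functions, multiplies some of them together, or inserts the function $1$. So for $D\ge1$ we may assume that (2) holds with $D-1$ for every $\mathbf g_m^*$.

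Put
$$w_s=\frac{1_{[1,N_s]}}{N_s}-\frac{1_{[1,N_{s-1}]}}{N_{s-1}},\qquad\Delta_s^{\mathbf g}(f_1,\dots,f_j)=\sum_nw_s(n)\prod_ig_i(n)f_i .$$
Then
$$\|w_s\|_1=\frac{2(N_s-N_{s-1})}{N_s}\le2,\qquad\|w_s(\cdot+n)-w_s\|_1\le\frac{4n}{N_{s-1}}\quad(n\ge0). \tag{16}$$

Choose $|h_s|\le1$ with $\int h_s\Delta^{\mathbf g}_s=\|\Delta_s^{\mathbf g}\|_1$, and define
$$u_s=\sum_nw_s(n)\,g_j(n)^{-1}\Big(h_s\prod_{i<j}g_i(n)f_i\Big).$$
Then $|u_s|\le2$, and $\int fu_s=\int h_s\Delta_s^{\mathbf g}(f_1,\dots,f_{j-1},f)$ for every bounded $f$. Taking $f=f_j$ gives
$$\Big(\sum_s\|\Delta_s^{\mathbf g}\|_1\Big)^2\le\Big\|\sum_su_s\Big\|_2^2\le4\ell+2\sum_{t=1}^\ell\sum_{s<t}\Big|\int u_s\bar u_t\Big|. \tag{17}$$

Next take $f=\bar u_t$. For every $n\geq 1$,
$$g_j(n)\bar u_t=\sum_{m\in\mathbb Z}w_t(n+m)\,\big(\langle g_j|1\rangle_m(n)\bar h_t\big)\prod_{i<j}\langle g_j|g_i\rangle_m(n)\bar f_i .$$
By (16), replacing $w_t(n+m)$ by $w_t(m)$ costs at most $4n/N_{t-1}$ in $L^\infty$. Since $w_s$ is supported on $[1,N_s]$, it follows that
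$$\Big|\int u_s\bar u_t\Big|\le\frac{8(N_s-N_{s-1})}{N_{t-1}}+\sum_{m\ge1}|w_t(m)|\,\big\|\Delta_s^{\mathbf g^*_m}(f_1,\dots,f_{j-1},\bar h_t,\bar f_1,\dots,\bar f_{j-1})\big\|_1 .$$

Sum this over $s<t$. The first terms telescope to at most $8$. In the second terms, neither the system $\mathbf g_m^*$ nor its input functions depend on $s$, so the induction hypothesis applies for each $m$. Therefore
$$\sum_{s<t}\Big|\int u_s\bar u_t\Big|\le8+14\,\ell^{\,1-2^{1-D}}.$$
The right side of (17) is thus at most
$$20\ell+28\,\ell^{\,2-2^{1-D}}\le49\,\ell^{\,2-2^{1-D}},$$
which proves (2).

For the consequences, note that $\|\Delta_s^{\mathbf g}\|_2^2\le2\|\Delta_s^{\mathbf g}\|_1$. If there are $\ell$ fluctuations of size $\varepsilon$, applying (2) to their endpoints gives $\ell\varepsilon^2\le28\,\ell^{1-2^{-D}}$. This is the stated fluctuation bound. It also shows that the $m$-th largest increment along any increasing sequence has $L^2$ norm at most $\sqrt{28}\,m^{-2^{-D-1}}$. These bounds are $r$-summable for $r>2^{D+1}$. ∎
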